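\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\L{\mathcal{L}}
\def\M{\mathsf{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Limit shapes for geodesic watermelons: the triangular conjecture and a cycloid in the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $k$ disjoint paths in a random planar environment, chosen to maximize their total weight. Such a family is called a geodesic watermelon. When the paths share their endpoints, the Robinson--Schensted--Knuth correspondence gives their weight. It does not directly say what the paths cost one another locally, or what region they occupy.

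We prove two results on these questions. First, the Young diagram of $n$ uniform points in a diamond has a triangular limit shape, as conjectured by Sj\"ostrand. This identifies the unknown function in his variational problem for unions of monotone subsequences. Second, the outermost paths of the $k$-watermelon in the directed landscape, divided by $k^{1/3}$, converge to two arches of a stretched cycloid of height $(3/(2\pi^2))^{1/3}$. Only the order $k^{1/3}$ was known. Both proofs tie paths with scattered starting points to a common source, using an auxiliary environment in which the cost of doing so can be computed exactly.
\end{abstract}

\section{Introduction}

A single optimal path in planar last passage percolation is, to first order, a straight line. When many disjoint paths are optimized together, they compete for the same favorable parts of the environment and push one another apart. In this article we study that competition in two settings: unions of order $\sqrt n$ increasing subsequences of a random permutation of size $n$, and families of $k$ paths in the directed landscape as $k\to\infty$.

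\subsection{Unions of increasing subsequences}

Let $\Sigma\subset\R^2$ be a finite set in which no two points share a coordinate. A \emph{chain} is a subset along which both coordinates increase. An \emph{antichain} is a subset along which one increases and the other decreases. Let $I_k(\Sigma)$ be the largest size of a union of $k$ chains, and $D_\ell(\Sigma)$ the largest size of a union of $\ell$ antichains. Greene \cite{Gr} showed that
\begin{equation}\label{greene}
I_k=\lambda_1+\dots+\lambda_k,\qquad D_\ell=\lambda_1'+\dots+\lambda_\ell',
\end{equation}
where $\lambda_i$ and $\lambda'_j$ are the row and column lengths of the Robinson--Schensted diagram of the permutation defined by $\Sigma$.

For $n$ uniform points in a square with sides parallel to the axes, the limit shape of this diagram was found by Logan and Shepp \cite{LS} and by Vershik and Kerov \cite{VK}. For more general densities, Deuschel and Zeitouni \cite{DeZ} described the first row by a variational problem. Sj\"ostrand \cite{Sj} extended this to the whole diagram. His variational problem contains one function, the fraction of points that can be covered by parallel chains of a given density. It is defined by a limit, and he did not determine it. He conjectured that the limit shape for the diamond $|x|+|y|<1$ is a triangle, which amounts to a formula for this function. Assuming the conjecture, he obtained explicit limit surfaces for the optimal unions in a uniform permutation. We know of no earlier proof of the conjecture.

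\subsection{The directed landscape and its watermelons}

The directed landscape $\L(x,s;y,t)$, defined for $s<t$, is the scaling limit of last passage values constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}. A continuous path $\gamma:[s,t]\to\R$ has length
\[
\|\gamma\|=\inf_{s=t_0<\dots<t_m=t}\ \sum_{i=1}^m\L(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i),
\]
and is a geodesic if $\|\gamma\|=\L(\gamma(s),s;\gamma(t),t)$. For nondecreasing $\mathbf x,\mathbf y\in\R^k$, let $\L(\mathbf x;\mathbf y)$ be the supremum of $\sum_i\|\gamma_i\|$ over paths $\gamma_i$ from $(x_i,0)$ to $(y_i,1)$ with $\gamma_1<\dots<\gamma_k$ on $(0,1)$. A tuple that attains it is an \emph{optimizer}. Write $0^k=(0,\dots,0)\in\R^k$. The \emph{$k$-watermelon} $\omega=(\omega_1,\dots,\omega_k)$ is the optimizer from $0^k$ to $0^k$. It exists and is unique almost surely \cite{DZ}.

Basu, Ganguly, Hammond and Hegde \cite{BGHH} showed that in lattice models the width of a watermelon grows like $k^{1/3}$. Dauvergne and Syed \cite[Theorem 1.6]{DS} recently proved that in the directed landscape
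\[
ck^{1/3}\le\max_t\omega_k(t)\le Ck^{1/3}
\]
with probability at least $1-e^{-dk}$, for some positive constants $c,C,d$. These results leave open whether the rescaled width converges and what shape the watermelon has.

\subsection{Main results}

Let $\phi(r)=1-(1-r)_+^2$ for $r\ge0$.

\begin{theorem}\label{T1}
Fix $\varrho>0$ and a rectangle with sides parallel to $(1,1)$ and $(1,-1)$, the first being $\varrho$ times as long as the second. Let $\Sigma_n$ consist of $n$ independent uniform points in this rectangle, and put $b=\sqrt{2n/\varrho}$. There is a constant $C=C(\varrho)$ such that, with probability tending to one,
\begin{equation}\label{mainbound}
\max_{k\ge1}\big|I_k(\Sigma_n)-n\,\phi(k/b)\big|\le Cn^{3/4}\sqrt{\log n}.
\end{equation}
Consequently, for every $r>0$,
\[
\frac{\lambda_{\lceil r\sqrt n\rceil}}{\sqrt n}\to\big(\sqrt{2\varrho}-\varrho r\big)_+\qquad\text{in probability}.
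\]
\end{theorem}

The case $\varrho=1$ is Sj\"ostrand's conjecture. The results that he derived from it therefore hold unconditionally.

Let $q=(3\pi/2)^{1/3}$, and define $a:[0,1]\to\R$ by
\begin{equation}\label{cycloid}
a\Big(\frac{\eta-\sin\eta}{2\pi}\Big)=\frac q\pi\cdot\frac{1-\cos\eta}{2},\qquad 0\le\eta\le2\pi.
\end{equation}
Its graph is one arch of a cycloid, stretched to have height $q/\pi$.

\begin{theorem}\label{T2}
As $k\to\infty$, the outermost paths of the $k$-watermelon satisfy
\[
k^{-1/3}\omega_k\to a,\qquad k^{-1/3}\omega_1\to-a
\]
uniformly on $[0,1]$, in probability. In particular,
\[
k^{-1/3}\max_t\omega_k(t)\to\Big(\frac3{2\pi^2}\Big)^{1/3}\approx0.534\qquad\text{in probability}.
\]
\end{theorem}

\subsection{Understanding the shapes}

The following heuristic connects the two theorems. It is not used in any proof.

Since $\phi(r)=2r-r^2$ for $r\le1$, Theorem \ref{T1} says that the loss caused by crowding is exactly quadratic in the density of paths. In the units of the directed landscape, paths with density $\rho$ and velocity $v$ should then lose $\iint(\rho v^2+\rho^2/2)\,dx\,dt$. For a parabolic profile of mass $k$ and half-width $A(t)$, this equals $\frac k5\int(\dot A^2+\frac{3k}{2A})\,dt$. The Euler--Lagrange equation is $\ddot A=-3k/(4A^2)$, which describes a radial Kepler orbit. The orbit that leaves the origin at time $0$ and returns at time $1$ is $A=k^{1/3}a$. The same kind of flow appears in the weak noise theory of the KPZ equation \cite{KMS}.

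Theorem \ref{T2} confirms the outline predicted by this calculation. We do not prove that the density inside the outline is parabolic.

\subsection{Organization of the paper}

Section \ref{outline} states the four propositions on which the theorems rest. Section \ref{prelim} records the known results that we use. Theorem \ref{T1} is proved in Section \ref{rect} and Theorem \ref{T2} in Section \ref{land}.

\section{An outline of the proofs}\label{outline}

Our arguments resemble a step in the proof of the three-arm estimate of Ganguly, Schweinsberg and Shuai \cite{GSS}, which builds on a surgery of Hammond \cite{Ham}. There, disjoint geodesics with different starting points are extended back to one common point. They then compete with a watermelon, whose weight is given by the RSK correspondence, while an independent Brownian motion accounts for their free endpoints.

That surgery is affordable because the starting points are very close together. Our starting points are far apart, and we need the leading constant. We therefore tie the paths together through an auxiliary random environment whose effect is known exactly. For Theorem \ref{T1} this environment is a random rectangular tableau. For Theorem \ref{T2} it is one additional Brownian line.

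\subsection{Outline of the proof of Theorem \ref{T1}}

The main step is an upper bound in a diagonal strip.

\begin{proposition}\label{strip}
Let $b$ and $k$ be positive integers and let $H>0$. If $\Pi$ is a Poisson process of unit intensity on $\{(x,y):0\le y\le H,\ 0<x-y\le b\}$, then
\[
\E[I_k(\Pi)]\le Hb\,\phi(k/b)+b^2.
\]
\end{proposition}

We prove this by placing a tableau with $k$ rows in front of the points and updating it as the points are read. The update leaves the law of the tableau unchanged. Comparison with a stationary process is a classical method for $k=1$, where the process is Hammersley's \cite{AD,CG}. Our update is the combinatorial $R$-matrix of a rectangle and a single cell; see \cite{Shi}. Greene invariants on a cylinder also appear, for a different purpose, in \cite{IMS}.

The error $b^2$ is negligible only in long strips. A reflection argument removes this restriction.

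\begin{proposition}\label{wide}
In the setting of Theorem \ref{T1}, there is $C=C(\varrho)$ such that, with probability tending to one,
\[
I_k(\Sigma_n)\le n\,\phi(k/b)+Cn^{3/4}\sqrt{\log n}\qquad\text{for all }k\ge0.
\]
\end{proposition}

No construction of good chains is needed. Applied to antichains, the same upper bound gives the matching lower bound through \eqref{greene}.

\subsection{Outline of the proof of Theorem \ref{T2}}

We probe the watermelon with one more path, started at $x\ge0$. The gain from adding it is
\[
\Delta_k(x)=\L\big((0^k,x);0^{k+1}\big)-\L(0^k;0^k).
\]
For $\beta\in\R$, define
\[
\psi_k(\beta)=k^{-2/3}\max_{x\ge0}\big\{\Delta_k(x)+2\beta k^{1/3}x\big\}
\]
and
\[
\Psi(\beta)=-q^2+\beta_+^2+\int_0^q2u\Big(\frac12+\frac1\pi\arctan\frac\beta u\Big)\,du.
\]
The function $\Psi$ is continuously differentiable, and a direct computation gives
\begin{equation}\label{supp}
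s(\beta):=\frac12\Psi'(\beta)=\frac1\pi\Big[q+\beta\Big(\frac\pi2+\arctan\frac\beta q\Big)\Big].
\end{equation}

\begin{proposition}\label{lln}
For each $\beta\in\R$, we have $\psi_k(\beta)\to\Psi(\beta)$ in probability.
\end{proposition}

In Brownian last passage percolation, an extra line with drift ties the added path to the source of the other $k$. This turns $\psi_k$ into a statistic of a spiked GUE matrix and its minor. We evaluate that statistic with the function that Kerov associated to interlacing sequences \cite{Ker}.

The optimal added path starts along a tangent to the watermelon. Its starting point therefore gives the support function of the outline.

\begin{proposition}\label{tangent}
For each $\beta\in\R$,
\[
\max_{0\le t\le1}\big\{k^{-1/3}\omega_k(t)+\beta t\big\}\to s(\beta)\qquad\text{in probability}.
\]
\end{proposition}

Finally, $\omega_k$ is concave up to a small error, so it is determined by its support function.

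\section{Results for tableaux and the directed landscape}\label{prelim}

Our words have distinct real letters, and our tableaux increase along rows and columns. We identify a tableau with its reading word, which lists the rows from bottom to top. For a word $u$, let $I_k(u)$ be the largest size of a union of $k$ increasing subsequences, and let $P(u)$ be its row insertion tableau. Two words are Knuth equivalent, written $u\equiv v$, if $P(u)=P(v)$. This relation respects concatenation.

\begin{proposition}[\cite{Ful,Gr,Sta}]\label{tab}
The following hold.
\begin{enumerate}
\item $I_k(u)$ is the number of cells in the first $k$ rows of $P(u)$. The first $k$ rows of $P(uv)$ depend only on $v$ and the first $k$ rows of $P(u)$.
\item Fix a shape $\nu$ and a set of $|\nu|+1$ letters. Row insertion $(T,x)\mapsto P(Tx)$ is a bijection from pairs using these letters, with $T$ of shape $\nu$, to tableaux on these letters whose shape is $\nu$ plus one cell. So is column insertion $(x,T)\mapsto P(xT)$.
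\item Jeu de taquin slides preserve the Knuth class. Promotion deletes the smallest entry, slides the hole to an outer corner, and fills it with a new largest entry. After relabeling, it permutes the standard tableaux of a given shape.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{DOV}, Lemma 10.2, Corollary 10.7 and Lemma 13.2]\label{dl}
The law of $\L$ is invariant under time shifts and under $\L(x,s;y,t)\mapsto\L(-y,-t;-x,-s)$. Almost surely, geodesics exist between all pairs of points with $s<t$, and there is a finite $R$ such that
\begin{equation}\label{shape}
\Big|\L(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le R\log^2(2+|x|+|y|)
\end{equation}
for all $x,y\in\R$ and $0\le s<t\le1$.
\end{proposition}

We also use that $\L$ satisfies the reverse triangle inequality. It follows that lengths add under concatenation and that pieces of geodesics are geodesics.

Let $B_1,B_2,\dots$ be independent standard Brownian motions started at $0$. A path from $(u,n)$ is a nonincreasing step function from $[u,1]$ to $\{1,\dots,n\}$. Its weight is the sum over $i$ of the increment of $B_i$ over the interval that it spends on line $i$. Let $\M_n(u_1,\dots,u_j)$ be the largest total weight of paths from $(u_1,n),\dots,(u_j,n)$ such that no two share a line on an interval of positive length.

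\begin{proposition}[\cite{DZ}, Theorems 1.2 and 1.4--1.7]\label{dz}
Almost surely, $\L(\mathbf x;\mathbf y)$ is continuous and optimizers exist for all $\mathbf x,\mathbf y$. For fixed endpoints the optimizer is almost surely unique. For fixed $k$, as $n\to\infty$, the process
\[
\Delta_{n,k}(x)=n^{1/6}\big(\M_n(0^k,2n^{-1/3}x)-\M_n(0^k)-2\sqrt n\big)+2n^{1/3}x
\]
converges in law to $\Delta_k$, uniformly on compact subsets of $[0,\infty)$.
\end{proposition}

We normalize GUE matrices so that every entry has variance one.

\begin{proposition}\label{gue}
Let $X$ be the upper left $n\times n$ corner of a GUE matrix $X^+$ of size $n+1$. Let $\mu_1>\mu_2>\cdots$ and $\mu_1^+>\mu_2^+>\cdots$ be their eigenvalues.
\begin{enumerate}
\item \textup{(\cite{Bar,BH})} The variables $\M_n(0^j)$, $j\le n$, and $\M_{n+1}(0^j)$, $j\le n+1$, have the same joint law as the partial sums $\mu_1+\dots+\mu_j$ and $\mu_1^++\dots+\mu_j^+$.
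\item \textup{(\cite{AGZ,Sos})} For fixed $j$, $n^{1/6}(\mu_j-2\sqrt n)$ converges in law to the $j$th Airy point $\mathcal A_j$. Moreover, $j^{-2/3}\mathcal A_j\to-q^2$ in probability.
\end{enumerate}
\end{proposition}

Part 1 is usually stated with the extra line visited last. Reversing time and the order of the lines gives the form above.

We close the section with two simple lemmas.

\begin{lemma}\label{straight}
Fix $C>0$. Almost surely, every geodesic with endpoints in $[-Ck^{1/3},Ck^{1/3}]\times[0,1]$ stays within horizontal distance $O(\log k)$ of the segment joining them, uniformly as $k\to\infty$.
\end{lemma}

\begin{proof}
Suppose a geodesic from $(x,s)$ to $(y,t)$ passes through $(z,r)$, at distance $d$ from the segment. Then $\L(x,s;y,t)=\L(x,s;z,r)+\L(z,r;y,t)$. The parabolic terms on the two sides differ by $d^2/(r-s)+d^2/(t-r)\ge4d^2$. Hence \eqref{shape} gives $4d^2\le3R\log^2(2+2Ck^{1/3}+d)$.
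\end{proof}

The next lemma is a form of the interlacing found in \cite{BGHH}.

\begin{lemma}\label{interlace}
Almost surely, for all $k$, all $x\ge0$ and every optimizer $\sigma$ from $(0^k,x)$ to $0^{k+1}$, we have $\sigma_k\le\omega_k\le\sigma_{k+1}$.
\end{lemma}

\begin{proof}
Suppose $x_1\le x_2$ and $y_1\le y_2$. Geodesics from $(x_1,s)$ to $(y_2,t)$ and from $(x_2,s)$ to $(y_1,t)$ must meet, so
\[
\L(x_1,s;y_1,t)+\L(x_2,s;y_2,t)\ge\L(x_1,s;y_2,t)+\L(x_2,s;y_1,t).
\]
Apply this on each interval of a partition, and note that the sums defining length decrease under refinement. For any two paths this gives
\[
\|\gamma\vee\gamma'\|+\|\gamma\wedge\gamma'\|\ge\|\gamma\|+\|\gamma'\|.
\]
The tuples $(\omega_i\wedge\sigma_{i+1})_{i\le k}$ and $(\sigma_1,\omega_1\vee\sigma_2,\dots,\omega_k\vee\sigma_{k+1})$ are strictly ordered on $(0,1)$. They have the endpoints of $\omega$ and of $\sigma$ respectively, and their combined length is at least that of $\omega$ and $\sigma$. Both are therefore optimizers. Uniqueness of $\omega$ gives $\omega_i\le\sigma_{i+1}$.

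The same argument for $(\omega_i\vee\sigma_i)_{i\le k}$ and $(\omega_1\wedge\sigma_1,\dots,\omega_k\wedge\sigma_k,\sigma_{k+1})$ gives $\sigma_i\le\omega_i$.
\end{proof}

\section{Watermelons in a tilted rectangle}\label{rect}

\subsection{Proof of Proposition \ref{strip}}

If $k\ge b$, the bound holds because $\E[\#\Pi]=Hb$. Assume that $k<b$, and put $m=b-k$.

A \emph{uniform tableau} on an interval is a $k\times m$ tableau whose entries are $km$ independent uniform points of that interval, arranged according to an independent uniformly chosen standard tableau. We define $k\times m$ tableaux $T_y$, for $0\le y\le H$, with entries in $(y,y+b]$. Let $T_0$ be a uniform tableau on $(0,b]$, independent of $\Pi$. As $y$ increases, the tableau changes by two kinds of moves.

\begin{itemize}
\item \emph{Shift.} When $y$ reaches the smallest entry, apply promotion, using $y+b$ as the new largest entry.
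\item \emph{Insertion.} When $y$ is the height of a point $(x,y)\in\Pi$, row insert $x$ into the current tableau $T$. By part 2 of Proposition \ref{tab}, there is a unique pair $(x',T')$, with $T'$ of shape $k\times m$, such that
\begin{equation}\label{Rmatrix}
Tx\equiv x'T'.
\end{equation}
Replace $T$ by $T'$.
\end{itemize}

A cell can be added to a rectangle only in row $1$ or row $k+1$. Call the insertion \emph{long} if the new cell of $P(Tx)$ is in row $1$, and \emph{short} otherwise. In a short insertion, the column insertion of $x'$ into $T'$ ends in the first column and so displaces nothing. In that case $T'$ consists of the first $k$ rows of $P(Tx)$.

Let $N_{\rm sh}$ be the number of shifts and $N_{\rm long}$ the number of long insertions.

\begin{lemma}\label{count}
Almost surely, $I_k(\Pi)\le km+N_{\rm sh}+N_{\rm long}$.
\end{lemma}

\begin{proof}
Let $F_y$ be the word formed by the $x$-coordinates of the points of $\Pi$ above height $y$, listed in order of height. Put $V_y=I_k(T_yF_y)$. Then $V_0\ge I_k(\Pi)$ and $V_H=km$. It suffices to show that $V$ drops by at most one at a shift or a long insertion, and does not drop at a short insertion.

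At a shift, deleting the smallest entry lowers $V$ by at most one. The slide does not change the Knuth class. Filling the corner adds a letter to the word, which cannot lower $V$.

At an insertion, $V$ changes from $I_k(TxF)$ to $I_k(T'F)$, where $F$ is the remaining word. By \eqref{Rmatrix},
\[
I_k(TxF)=I_k(x'T'F)\le1+I_k(T'F).
\]
If the insertion is short, then $P(Tx)$ and $T'$ have the same first $k$ rows. Part 1 of Proposition \ref{tab} then gives $I_k(TxF)=I_k(T'F)$.
\end{proof}

\begin{lemma}\label{rates}
We have $\E[N_{\rm sh}]=Hkm/b$ and $\E[N_{\rm long}]=Hk$.
\end{lemma}

\begin{proof}
Condition on the heights of the points of $\Pi$, which form a Poisson process of rate $b$.The point at height $y$ then has its $x$-coordinate uniform on $(y,y+b]$, independently of the others. We claim that $T_y$ is always a uniform tableau on $(y,y+b]$.

Between insertions, the set of entries does not change modulo $b$. The relative order changes by a power of promotion, and the exponent depends only on that set. By part 3 of Proposition \ref{tab}, uniformity is preserved.

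At an insertion, $x$ is independent of $T$. Given the set of $km+1$ letters involved, the pair $(T,x)$ is uniform among all pairs using them. The map $(T,x)\mapsto(x',T')$ is a bijection, so $(x',T')$ is uniform as well. Hence $T'$ is a uniform tableau, and the claim follows by induction.

In an interval of length $\delta$ without insertions, each of the $km$ uniform residues modulo $b$ is passed $\delta/b$ times on average. This gives the first formula.

For the second, let $f$ be the number of standard tableaux of shape $k\times m$, and let $f^+$ be the number for this shape with a cell added to row $1$. By part 2 of Proposition \ref{tab} and the hook length formula, an insertion is long with probability
\[
\frac{f^+}{(km+1)f}=\prod_{j=1}^m\frac{k+j-1}{k+j}=\frac{k}{k+m}=\frac kb.
\]
The expected number of insertions is $Hb$.
\end{proof}

The two lemmas give
\[
\E[I_k(\Pi)]\le km+H\Big(k+\frac{k(b-k)}b\Big)\le b^2+Hb\,\phi(k/b).
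\]
This proves the proposition. \qed

\subsection{Proof of Proposition \ref{wide}}

Use the coordinates $\tau=(x+y)/2$ and $w=x-y$, which preserve area. After a dilation and a translation, the rectangle is
\[
\mathcal R=\{0\le\tau\le h,\ 0\le w\le b\},\qquad h=\varrho b/2,\qquad hb=n.
\]
Call the graph of a $2$-Lipschitz function $w=\gamma(\tau)$ from $[0,h]$ to $[0,b]$ a \emph{curve}. A subset of $\Sigma_n$ is a chain exactly when it lies on a curve. The bound is trivial for $k=0$ and for $k\ge b$, so assume that $1\le k<b$.

Let $J=\lceil n^{1/4}\rceil$, and divide $[0,b]$ into equal intervals $U_1,\dots,U_J$. A \emph{type} is a $J\times J$ matrix $\mathbf m$ of nonnegative integers with sum $k$. Let $Y_{\mathbf m}(\Sigma)$ be the largest number of points of $\Sigma$ covered by $k$ curves, of which $m_{ij}$ start in $U_i$ and end in $U_j$. Then $I_k=\max_{\mathbf m}Y_{\mathbf m}$.

We first bound the mean of $Y_{\mathbf m}(\Pi)$, where $\Pi$ is a Poisson process of unit intensity. Stack $N$ copies of $\mathcal R$ in the $\tau$ direction, separated by gaps of length $b/(2J)$. In the copies, choose optimal families of type $\mathbf m$ and of the transposed type alternately. Reflection in $\tau$ shows that the two types have the same mean.

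For each $j$, the number of curves ending in $U_j$ in one copy equals the number starting in $U_j$ in the next. These curves can be joined across the gap without violating the Lipschitz condition. We obtain $k$ chains in a strip of the kind considered in Proposition \ref{strip}, with width $b'=\lfloor b\rfloor+1$ and height $N(h+b/(2J))+b/2$. Apply that proposition, divide by $N$, and let $N\to\infty$. The result is
\[
\E[Y_{\mathbf m}(\Pi)]\le\Big(h+\frac b{2J}\Big)b'\phi(k/b')\le n\,\phi(k/b)+Cn^{3/4},
\]
where we used $b'\phi(k/b')\le b\,\phi(k/b)+1$.

Adding, removing or moving one point changes $Y_{\mathbf m}$ by at most one. Hence
\[
\E[Y_{\mathbf m}(\Sigma_n)]\le\E[Y_{\mathbf m}(\Pi)]+\sqrt n,
\]
and the bounded differences inequality gives
\[
\P\big(Y_{\mathbf m}(\Sigma_n)>\E[Y_{\mathbf m}(\Sigma_n)]+u\big)\le e^{-2u^2/n}.
\]
There are at most $(b+1)^{J^2+1}$ choices of $k$ and $\mathbf m$. A union bound with $u=2J\sqrt{n\log n}$ finishes the proof. \qed

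\subsection{Proof of Theorem \ref{T1}}

The reflection $(x,y)\mapsto(x,-y)$ exchanges chains with antichains and replaces $\varrho$ by $1/\varrho$. Put $b^*=\sqrt{2n\varrho}$, so that $bb^*=2n$. By Proposition \ref{wide}, with probability tending to one,
\[
I_k\le n\,\phi(k/b)+\eps_n,\qquad D_\ell\le n\,\phi(\ell/b^*)+\eps_n
\]
for all $k$ and $\ell$, where $\eps_n=Cn^{3/4}\sqrt{\log n}$.

Given $k$, take $\ell=\lambda_k$. The first $k$ rows and the first $\ell$ columns cover the diagram, and they overlap in $k\ell$ cells. Thus \eqref{greene} gives $I_k+D_\ell=n+k\ell$. With $r=k/b$ and $r^*=\ell/b^*$, we obtain
\[
I_k\ge n\big[2rr^*+(1-r^*)_+^2\big]-\eps_n\ge n\,\phi(r)-\eps_n.
\]
The last step holds because the bracket is smallest at $r^*=(1-r)_+$, where it equals $\phi(r)$. This proves \eqref{mainbound}.

Since the $\lambda_i$ decrease,
\[
\frac{I_{k+j}-I_k}j\le\lambda_k\le\frac{I_k-I_{k-j}}j\qquad\text{for }1\le j<k.
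\]
Take $k=\lceil r\sqrt n\rceil$ and $j=\lceil n^{3/8}\rceil$. By \eqref{mainbound}, both sides equal $(n/b)\phi'(k/b)+o(\sqrt n)$. Finally, $(n/b)\phi'(k/b)=(\sqrt{2n\varrho}-\varrho k)_+$. \qed

\section{Watermelons in the directed landscape}\label{land}

\subsection{Proof of Proposition \ref{lln}}

In this subsection we let $n\to\infty$ first and then $k\to\infty$. We write $Z_{n,k}\Rightarrow c$ if
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\P(|Z_{n,k}-c|>\eps)=0\qquad\text{for every }\eps>0.
\]
Put $\kappa=n^{1/6}k^{1/3}$ and $\theta=\sqrt n+\beta\kappa$. Add the drift $\theta$ to $B_{n+1}$, and write $\M^\theta_{n+1}$ for the resulting last passage values.

Among disjoint paths from $(0,n+1)$, at most one spends positive time on line $n+1$. Therefore
\[
\M^\theta_{n+1}(0^{k+1})=\max_{0\le u\le1}\big\{B_{n+1}(u)+\theta u+\M_n(0^k,u)\big\}.
\]
Substitute $u=2n^{-1/3}x$, and let $W(x)=n^{1/6}B_{n+1}(2n^{-1/3}x)$, which is a Brownian motion of variance $2$. Then
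\begin{align}
\psi_{n,k}(\beta)&:=k^{-2/3}\max_{0\le x\le n^{1/3}/2}\big\{W(x)+\Delta_{n,k}(x)+2\beta k^{1/3}x\big\}\notag\\
&\phantom{:}=n^{1/6}k^{-2/3}\big(\M^\theta_{n+1}(0^{k+1})-\M_n(0^k)-2\sqrt n\big).\label{tie}
\end{align}

Adding the drift multiplies the law of the Brownian motions by $\exp(\theta B_{n+1}(1)-\theta^2/2)$. Without drift, $B_{n+1}(1)=\M_{n+1}(0^{n+1})-\M_n(0^n)$. Under part 1 of Proposition \ref{gue}, this corresponds to $\Tr X^+-\Tr X$, which is the last diagonal entry of $X^+$. That identity in law therefore holds with drift $\theta$ if we take
\[
X^+=\begin{pmatrix}X&v\\v^*&g+\theta\end{pmatrix}.
\]
Here $X$ is an $n\times n$ GUE matrix, $v$ is a standard complex Gaussian vector, $g$ is a standard real Gaussian, and the three are independent. This is a spiked model of the kind studied in \cite{BBP}. From now on, $\mu_i^+$ denotes the eigenvalues of this matrix.

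\begin{lemma}\label{secular}
Fix $\zeta$ with $\im\zeta>0$, and put $z=2\sqrt n+n^{-1/6}k^{2/3}\zeta$. Then
\[
\frac1\kappa\cdot\frac{\det(z-X^+)}{\det(z-X)}\Rightarrow\sqrt\zeta-\beta,
\]
where the root is taken in the upper half-plane.
\end{lemma}

\begin{proof}
Let $G=(z-X)^{-1}$. The ratio of determinants equals $z-\theta-g-v^*Gv$. Put
\[
p=z/2-\E[\Tr G],\qquad V=\E[\Tr G^*G].
\]
Since $\Tr G^*G=-\im\Tr G/\im z$, we have $\im p>0$ and $V\le|p|/\im z$. Also $\im z=k\im\zeta/\kappa$, so
\begin{equation}\label{var}
\frac V{\kappa^2}\le\frac{|p/\kappa|}{k\im\zeta}.
\end{equation}

The eigenvalues of $X$ form a determinantal process with a Hermitian kernel. For such a process, the variance of $\sum_if(\mu_i)$ is at most $\E\sum_i|f(\mu_i)|^2$. Combining this with a Gaussian computation in $v$ gives
\begin{equation}\label{var2}
\E\big|\Tr G-\E[\Tr G]\big|^2\le V,\qquad \E\big|v^*Gv-\Tr G\big|^2=V.
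\end{equation}

Gaussian integration by parts gives $z\,\E[\Tr G]=n+\E[(\Tr G)^2]$. Hence $|p^2-(z^2/4-n)|\le V$. For fixed $k$, we have $(z^2/4-n)/\kappa^2\to\zeta$ as $n\to\infty$. With \eqref{var}, this shows that $p/\kappa$ stays bounded and that $(p/\kappa)^2\Rightarrow\zeta$. Since $\im p>0$, it follows that $p/\kappa\Rightarrow\sqrt\zeta$. Also $V/\kappa^2\Rightarrow0$.

Now write
\[
z-\theta-g-v^*Gv=p+(z/2-\theta)-g-\big(v^*Gv-\E[\Tr G]\big).
\]
After division by $\kappa$, the second term tends to $-\beta$. The third tends to zero, and so does the fourth by \eqref{var2}.
\end{proof}

\begin{lemma}\label{prelimit}
For each $\beta\in\R$, we have $\psi_{n,k}(\beta)\Rightarrow\Psi(\beta)$.
\end{lemma}

\begin{proof}
Write $\hat\mu=n^{1/6}k^{-2/3}(\mu-2\sqrt n)$ for a rescaled eigenvalue, and let
\[
\xi(y)=\#\{i:\hat\mu_i^+>y\}-\#\{i:\hat\mu_i>y\}.
\]
The eigenvalues interlace, so $\xi$ takes only the values $0$ and $1$. By \eqref{tie}, $\psi_{n,k}(\beta)$ has the same law as
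\begin{equation}\label{stat}
\hat\mu_{k+1}^++\sum_{i\le k}(\hat\mu_i^+-\hat\mu_i)=\hat\mu_{k+1}^++\int_{\hat\mu_k}^\infty\xi(y)\,dy.
\end{equation}

For $\im\zeta>0$ and real $c$, we have $\arg(\zeta-c)=\int_{-\infty}^c\im\zeta\,|\zeta-y|^{-2}\,dy$. The argument of the ratio in Lemma \ref{secular} is therefore $\int\xi(y)\im\zeta\,|\zeta-y|^{-2}\,dy$.

The function $\arg(\sqrt\zeta-\beta)$ is bounded and harmonic. It has the same representation with $\xi$ replaced by its boundary values divided by $\pi$, namely
\[
\xi_\beta(-u^2)=\frac12+\frac1\pi\arctan\frac\beta u\quad(u>0),\qquad \xi_\beta(y)=\mathbf 1_{\{y<\beta_+^2\}}\quad(y>0).
\]
The Poisson kernels span a dense subspace of $L^1(\R)$, and $0\le\xi\le1$. Hence Lemma \ref{secular} implies
\begin{equation}\label{weak}
\int f\xi\Rightarrow\int f\xi_\beta\qquad\text{for every }f\in L^1(\R).
\end{equation}

By part 2 of Proposition \ref{gue} and interlacing,
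\[
\hat\mu_1\Rightarrow0,\qquad \hat\mu_k\Rightarrow-q^2,\qquad \hat\mu_{k+1}^+\Rightarrow-q^2.
\]
The function $\xi$ equals one on $(\hat\mu_1,\hat\mu_1^+)$ and vanishes above $\hat\mu_1^+$. Applying \eqref{weak} to the indicator of $[\beta_+^2+1,\beta_+^2+2]$ shows that $\hat\mu_1^+\le\beta_+^2+2$ with probability tending to one. We may therefore cut off the integral in \eqref{stat} at $\beta_+^2+2$. By \eqref{weak}, the expression in \eqref{stat} tends to
\[
-q^2+\int_{-q^2}^\infty\xi_\beta(y)\,dy=\Psi(\beta).\qedhere
\]
\end{proof}

We now pass to the directed landscape. Any maximizer $x$ in the definition of $\psi_{n,k}(\beta)$ satisfies
\[
2k^{-1/3}x\le\psi_{n,k}(\beta+1)-\psi_{n,k}(\beta).
\]
By Lemma \ref{prelimit}, for every sufficiently large constant $C$ we may restrict the maximum to $[0,Ck^{1/3}]$ without affecting its limit. On this interval $W$ has order $k^{1/6}$, so it can be dropped. Proposition \ref{dz} now gives
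\[
k^{-2/3}\max_{0\le x\le Ck^{1/3}}\big\{\Delta_k(x)+2\beta k^{1/3}x\big\}\to\Psi(\beta)\qquad\text{in probability}.
\]

Ignoring the disjointness of the last path gives $\Delta_k(x)\le\L(x,0;0,1)$. By \eqref{shape}, the maximum defining $\psi_k(\beta)$ is attained. Moreover, if $C$ is large, then for all large $k$ the range $x>Ck^{1/3}$ contributes less than $\Psi(\beta)-1$. This proves the proposition. \qed

\subsection{Proof of Proposition \ref{tangent}}

Let $\Lambda=\beta k^{1/3}$, and let $x_k$ be the smallest maximizer in the definition of $\psi_k(\beta)$. For $\delta>0$,
\[
\psi_k(\beta\pm\delta)\ge\psi_k(\beta)\pm2\delta k^{-1/3}x_k.
\]
Proposition \ref{lln} and \eqref{supp} therefore give $k^{-1/3}x_k\to s(\beta)$ in probability. It remains to prove that
\begin{equation}\label{goal}
k^{-1/3}\Big(\max_t\{\omega_k(t)+\Lambda t\}-x_k\Big)\to0\qquad\text{in probability}.
\end{equation}
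We may work on the event that $x_k\le(s(\beta)+1)k^{1/3}$.

Let $\sigma$ be an optimizer from $(0^k,x_k)$ to $0^{k+1}$, and put $\gamma=\sigma_{k+1}$. We will use two observations.

First, let $\gamma'$ be a path from $(x,0)$ to $(\gamma(r),r)$, where $x\ge0$, such that $\gamma'>\sigma_k$ on $(0,r)$. Replacing the initial part of $\gamma$ by $\gamma'$ gives an admissible tuple from $(0^k,x)$. By the choice of $x_k$,
\begin{equation}\label{swap}
\|\gamma'\|+2\Lambda x\le\big\|\gamma|_{[0,r]}\big\|+2\Lambda x_k.
\end{equation}

Second, suppose that $M\ge0$, that $t_0\in(0,1]$, and that $z=M-\Lambda t_0$ satisfies
\begin{equation}\label{compare}
\L(M,0;z,t_0)+2\Lambda M\le\L(x_k,0;z,t_0)+2\Lambda x_k.
\end{equation}
For every $x$,
\[
-\frac{(x-z)^2}{t_0}+2\Lambda x=-\frac{(x-M)^2}{t_0}+2\Lambda M-\Lambda^2t_0.
\]
So \eqref{shape} and \eqref{compare} imply
\[
(x_k-M)^2\le2R\log^2(2+2M+x_k+|\Lambda|),
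\]
and hence
\begin{equation}\label{close}
|M-x_k|=O(\log k).
\end{equation}

\medskip\noindent\emph{Upper bound in \eqref{goal}.}
Let $M=\max_t\{\gamma(t)+\Lambda t\}$, and let $t_0$ attain this maximum. Suppose that $M>x_k$, so that $t_0>0$. Let $\gamma'$ be a geodesic from $(M,0)$ to $(\gamma(t_0),t_0)$, and let $r$ be the first time at which it meets $\gamma$.

Before time $r$ it lies to the right of $\gamma$, so \eqref{swap} applies to $\gamma'|_{[0,r]}$. Add the length of $\gamma'|_{[r,t_0]}$ to both sides. The length on the left becomes $\L(M,0;\gamma(t_0),t_0)$. The length on the right becomes that of a path from $(x_k,0)$ to $(\gamma(t_0),t_0)$. Thus \eqref{compare} holds, and \eqref{close} gives $M\le x_k+O(\log k)$. Since $\omega_k\le\gamma$ by Lemma \ref{interlace}, the upper bound follows.

\medskip\noindent\emph{Lower bound in \eqref{goal}.}
Fix $\eps>0$, and suppose that
\[
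\max_t\{\omega_k(t)+\Lambda t\}<x_k-2\eps k^{1/3}.
\]
Put $M=x_k-\eps k^{1/3}$. Taking $t=0$ and $t=1$ shows that $M>\max\{0,\Lambda\}$. The function $\gamma(t)+\Lambda t$ moves from $x_k$ to $\Lambda$, so it equals $M$ at some $t_0\in(0,1)$.

Let $\gamma'$ be a geodesic from $(M,0)$ to $(\gamma(t_0),t_0)$. By Lemma \ref{straight}, it stays within $O(\log k)$ of the line $t\mapsto M-\Lambda t$. This line lies at least $\eps k^{1/3}$ to the right of $\omega_k$, and $\omega_k\ge\sigma_k$ by Lemma \ref{interlace}. For large $k$, then, \eqref{swap} applies with $r=t_0$ and gives \eqref{compare}. Now \eqref{close} gives $\eps k^{1/3}=O(\log k)$, which is false for large $k$. \qed

\subsection{Proof of Theorem \ref{T2}}

We first show that $\omega_k$ is nearly concave. Let $\gamma$ be a geodesic between two points of the graph of $\omega_k$. We claim that $\omega_k\ge\gamma$ wherever $\gamma$ is defined. Otherwise, replace $\omega_k$ by $\gamma$ on a maximal interval on which $\omega_k<\gamma$. This preserves the ordering and does not decrease the length, which contradicts uniqueness.

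In particular, $\omega_k$ lies to the right of the geodesic from $(0,0)$ to $(0,1)$. Together with Proposition \ref{tangent} for $\beta=0$, this gives $\max|\omega_k|\le Ck^{1/3}$ with probability tending to one. By Lemma \ref{straight}, $\omega_k$ falls at most $O(\log k)$ below any of its chords. Let $a_k$ be the least concave majorant of $k^{-1/3}\omega_k$. Then
\[
\max_t\big|a_k(t)-k^{-1/3}\omega_k(t)\big|\to0\qquad\text{in probability}.
\]

The function $a_k$ is nonnegative and vanishes at $0$ and $1$. By Proposition \ref{tangent}, every subsequence has a further subsequence along which, almost surely,
\[
\max_t\{a_k(t)+\beta t\}\to s(\beta)\qquad\text{for all rational }\beta.
\]
By \eqref{supp}, $s(\beta)\to0$ as $\beta\to-\infty$, and $s(\beta)-\beta\to0$ as $\beta\to\infty$. So along this subsequence the $a_k$ are equicontinuous at $0$ and $1$. They are equicontinuous in the interior because they are bounded and concave. Any uniform limit is a continuous concave function with support function $s$, and hence equals
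\[
t\mapsto\inf_\beta\{s(\beta)-\beta t\}.
\]

To identify this function, put $\beta=-q\cot(\eta/2)$ with $0<\eta<2\pi$. Then $\pi/2+\arctan(\beta/q)=\eta/2$, and \eqref{supp} gives
\[
s'(\beta)=\frac{\eta-\sin\eta}{2\pi},\qquad s(\beta)-\beta s'(\beta)=\frac q\pi\sin^2\frac\eta2.
\]
The derivative $s'$ increases from $0$ to $1$. The infimum is therefore attained where $s'(\beta)=t$, and it equals $a(t)$ by \eqref{cycloid}. This proves that $k^{-1/3}\omega_k\to a$ uniformly, in probability.

By the symmetries in Proposition \ref{dl}, $\omega_1$ has the same law as $t\mapsto-\omega_k(1-t)$. Since $a(1-t)=a(t)$, the statement for $\omega_1$ follows. Finally, $\max a=q/\pi=(3/(2\pi^2))^{1/3}$. \qed

\end{document}
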